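# The classification of amenable group kernels on Kirchberg algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Connes, Jones and Ocneanu classified the injective homomorphisms from a countable amenable group Γ to the outer automorphism group of the hyperfinite II₁ factor. We solve the corresponding problem for Kirchberg algebras, with arbitrary lifting obstruction. Twisted equivariant KK-theory is a complete invariant. If Γ is torsion-free, the conjugacy classes are exactly the homotopy classes of maps from BΓ to the classifying space of a 2-group. The proof of the second statement uses a discrete version of the Baez–Stevenson group $G\ltimes_H EH$.

## 1. Introduction

A Kirchberg algebra $A$ is a separable, nuclear, simple, purely infinite C\*-algebra. It is either unital or stable. A **Γ-kernel** on $A$ is an injective homomorphism $\Gamma\to\mathrm{Out}(A)$. It lifts to automorphisms $\alpha_g$ and unitary multipliers $u_{g,h}$ with

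$$\alpha_g\alpha_h=\mathrm{Ad}(u_{g,h})\,\alpha_{gh},\qquad \alpha_g(u_{h,k})\,u_{g,hk}=\omega(g,h,k)\,u_{g,h}\,u_{gh,k},\tag{1}$$

where $\omega\in Z^3(\Gamma,\mathbb T)$. A solution of (1) is an **ω-action**, also called an anomalous action. It is **outer** if $\alpha_g$ is outer for $g\ne1$. The class $[\omega]$ is the lifting obstruction.

On the hyperfinite II₁ factor, $[\omega]$ classifies the kernels of an amenable group up to conjugacy. Izumi [I, §2] poses the classification and realization problems for C\*-algebras.

### Previous results

- Gabe and Szabó [GS] classified outer actions of amenable groups on Kirchberg algebras by $KK^\Gamma$. This covers $\omega=1$. With Meyer's work [M], it gives a homotopy classification of actions of torsion-free amenable groups.
- Izumi [I] classified $\mathbb Z^n$-kernels on the strongly self-absorbing Kirchberg algebras satisfying the UCT.
- Girón Pacheco and Szabó [GPS] classified kernels of finite groups that have the Rokhlin property.
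- Arano, Kitamura and Kubota [AKK] constructed a Kasparov theory $KK^{\Gamma,\omega}$ for ω-actions, and [GKN] proves a stable uniqueness theorem for it. Homotopy invariants of kernels were built from crossed modules in [GIP] and [PT].

To my knowledge, no classification was known for general amenable groups and general obstructions. The very recent preprints arXiv:2612.11494 and arXiv:2612.07496 concern strongly outer actions and approximation properties of tensor category actions. I use nothing from them and have not compared them with this paper in detail.

### New results

**Theorem A.** *Let Γ be a countable amenable group, and let $A,B$ be stable Kirchberg algebras with outer ω-actions. For every invertible $x\in KK^{\Gamma,\omega}(A,B)$ there is a cocycle conjugacy $A\to B$ inducing $x_*$ on K-theory.*

*Hence two Γ-kernels on a Kirchberg algebra are conjugate if and only if they have $KK^{\Gamma,\omega}$-equivalent lifts for a common ω. In the unital case the equivalence must preserve $[1]$.*

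In §6 we define a space $X_A$ and a class $c(\alpha)\in[B\Gamma,X_A]$ for every kernel α. For stable $A$ there is a fibration $B\mathrm{Aut}(A)\to X_A\to K(\mathbb T,3)$, where $\mathbb T$ is discrete.

**Theorem B.** *Let Γ be countable, amenable and torsion-free, and let $A$ be any Kirchberg algebra. Then $c$ is a bijection*
$$\{\Gamma\text{-kernels on }A\}/\text{conjugacy}\;\longrightarrow\;[B\Gamma,X_A].$$

Neither theorem assumes the UCT or any finiteness condition on Γ.

**Corollary C.** *Let Γ be as in Theorem B. Let $A$ be $\mathcal O_2$ or $M_{\mathfrak P^\infty}\otimes\mathcal O_\infty$, for a possibly empty set of primes $\mathfrak P$. The conjugacy classes of Γ-kernels on $A$ form a group $\mathcal F_A(\Gamma)$ under tensor product. Izumi's invariant*
$$\widetilde{\mathrm{ob}}:\mathcal F_A(\Gamma)\to H^3(\Gamma,K_0^\#(A)),\qquad K_0^\#(A)=(K_0(A)\oplus\mathbb R)/\mathbb Z([1],-1),$$
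*is surjective. Its kernel is in bijection with $[B\Gamma,\tilde Y]$, where $\tilde Y$ is the 3-connected cover of $B\mathrm{Aut}(A\otimes\mathbb K)$.*

The surjectivity proves Izumi's realization conjecture [I, §3.2] for all torsion-free amenable groups.

### Method

Baez and Stevenson [BS] classify cocycles with values in a crossed module $H\to G$. They enlarge $G$ by a contractible group $EH$, which reduces the problem to the ordinary group $G\ltimes_H EH$.

That group is not locally compact, so C\*-classification does not apply to it. We replace $EH$ by a countable amenable acyclic group. This kills any cocycle with values in $\mathbb Q/\mathbb Z$ by an extension that K-theory cannot detect (Theorem 5), and leads to Theorem B. For Theorem A we kill the cocycle by a compact extension and then descend.

## 2. Preliminaries

All C\*-algebras, other than multiplier and sequence algebras, are separable. Groups are second countable and locally compact, and Γ is always discrete and amenable. Cochains and ω-actions are normalized and continuous, with the strict topology on $UM(A)$.

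Tensor products multiply the cocycles. **Rescaling** $u$ by a scalar 2-cochain ν changes ω to $\omega\,d\nu$.

Introduce symbols $a\lambda_g$ of degree $g$, for $a\in M(A)$, with product
$$(a\lambda_g)(b\lambda_h)=a\,\alpha_g(b)\,u_{g,h}\lambda_{gh}.$$
Then (1) is equivalent to
$$x(yz)=\omega(g,h,k)\,(xy)z\qquad\text{for } x,y,z\text{ of degrees }g,h,k.\tag{2}$$

A **morphism** $(A,\alpha,u)\to(B,\beta,v)$ consists of a nondegenerate \*-homomorphism $\varphi:A\to B$ and a continuous family $w_g\in UM(B)$ such that $a\lambda_g\mapsto\varphi(a)w_g\lambda_g$ is multiplicative. The isomorphisms are the cocycle conjugacies.

Write $(\varphi,w)\approx(\psi,w')$ if there are $y_n\in UM(B)$ with
$$y_n\varphi(a)w_g\beta_g(y_n)^*\to\psi(a)w'_g\qquad(a\in A),$$
uniformly for $g$ in compact sets. This equivalence relation respects composition and tensor products. Rescaling both actions by the same cochain changes neither the morphisms nor ≈.

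Suppose ω is a coboundary on $G$. Rescaling and Packer–Raeburn stabilization [PR] then turn ω-actions into ordinary actions, so $KK^G$ is defined for them. It does not depend on the rescaling, because a common scalar factor cancels in the equivariance relation $V_gV_h\xi=u_{g,h}(V_{gh}\xi)v_{g,h}^*$.

We use the following known results.

**(F1)** [AKK] The category $KK^{\Gamma,\omega}$ is universal for homotopy invariant, stable, split exact functors on ω-actions. So if $q:G\to\Gamma$ makes $q^*\omega$ a coboundary, pullback extends uniquely to a functor $q^*:KK^{\Gamma,\omega}\to KK^G$. By uniqueness, these functors are compatible with further pullback.

**(F2)** [GN] If morphisms of ω-actions of Γ satisfy $\Psi\Phi\approx\mathrm{id}$ and $\Phi\Psi\approx\mathrm{id}$, then Φ is ≈-equivalent to an isomorphism.

**(F3)** [GS, §§5–6] Let $G$ be amenable, and consider isometrically shift-absorbing actions on stable Kirchberg algebras. For discrete $G$ these are the outer actions.

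- Every invertible $KK^G$-class lifts to a cocycle conjugacy.
- If the target has the form $(B\otimes\mathbb K,\beta\otimes\mathrm{id})$, every class comes from a possibly degenerate cocycle embedding.
- For such a target, two equivariant embeddings with the same class are asymptotically unitarily equivalent, through unitaries that are asymptotically invariant uniformly on compact sets.

**(F4)** [GS, §6; S1] For amenable $G$, let $O_G\cong\mathcal O_\infty$ be the infinite tensor power of the quasi-free action defined by $L^2(G)^{\oplus\infty}$. Tensoring with $O_G$ makes any action isometrically shift-absorbing, and $\mathbb C\to O_G$ is a $KK^G$-equivalence. The action $O_\Gamma$ is strongly self-absorbing. We put
$$D=O_\Gamma\otimes\mathbb K.$$

**(F5)** [HK; T; MN] There is a nuclear proper Γ-algebra that is $KK^\Gamma$-equivalent to $\mathbb C$ (see [M, Theorem 3.2]). If Γ is torsion-free, then $C^*(\Gamma)$ satisfies the UCT and has K-theory $K_*(B\Gamma)$. In that case a $KK^\Gamma$-class is invertible as soon as its underlying KK-class is.

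**(F6)** [D] For a stable Kirchberg algebra $A$ and a finite connected pointed complex $Z$, there are natural bijections
$$\pi_0\mathrm{Aut}(A)\cong KK(A,A)^\times,\qquad [Z,\mathrm{Aut}(A)]_*\cong KK(A,C_0(Z\setminus *)\otimes A).$$
For the algebras in Corollary C, $\mathrm{Aut}(A)$ is weakly contractible.

We need (F3) for our nondegenerate morphisms.

**Lemma 1.** *In the setting of (F3), also for cocycle actions, every $KK^G$-class comes from a morphism. Two morphisms with the same class are ≈-equivalent.*

*Proof.* Up to isomorphism, the actions are ordinary actions of the form $\beta\otimes\mathrm{id}_{\mathbb K}$.

Let $(\varphi,w)$ be a cocycle embedding. The equivariant Hilbert module $\overline{\varphi(A)B}$ is full, since $B$ is simple. It is isomorphic to its own infinite multiple, since $A$ is stable. By the Brown–Kasparov stabilization theorems it is isomorphic to $B$ as a Hilbert module. Transporting its structure to $B$ gives a morphism with the same class.

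For uniqueness we use Connes' matrix trick. Let $(\varphi,w)$ and $(\psi,w')$ have the same class. Give $M_2(B)$ the action $\mathrm{Ad}(w_g\oplus w'_g)\beta_g$, stabilize, and apply (F3) to the equivariant embeddings $\varphi\oplus0$ and $0\oplus\psi$. The $(2,1)$ entries of the resulting unitaries are contractions $x_n\in B$. They satisfy $x_n^*x_n\to1$ strictly, and
$$x_n\varphi(a)x_n^*\to\psi(a),\qquad w_g\beta_g(x_n)^*-x_n^*w'_g\to0$$
uniformly on compact sets.

Choose isometries $s_n,t_n\in M(B)$ with $s_ns_n^*+t_nt_n^*=1$, with $s_n\to1$ strictly, and with $\|(s_n-1)x_n\|\to0$. The unitaries
$$y_n=s_nx_ns_n^*+s_n(1-x_nx_n^*)^{1/2}t_n^*-t_n(1-x_n^*x_n)^{1/2}s_n^*+t_nx_n^*t_n^*$$
satisfy $(y_n-x_n)b\to0$ for all $b\in B$. They therefore implement ≈. ∎

**Lemma 2.** *For an outer ω-action of Γ on a stable Kirchberg algebra $A$, there is an isomorphism $A\cong A\otimes D$ inducing the canonical map on K-theory.*

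*Proof.* Write $A=A_0\otimes\mathbb K$ with $A_0$ unital and $[1]=0$. Up to an inner automorphism, $\alpha_g=\alpha^0_g\otimes\mathrm{id}$. Inner automorphisms act trivially on central sequences, so α induces an ordinary Γ-action on them.

The central ultrapower of $A_0$ is simple and purely infinite [KP], and the action on it is outer [N, Lemma 2]. By Kishimoto's lemma [K], it contains a nonzero projection $q$ with $\|q\alpha_g(q)\|$ as small as we wish for any finitely many $g\ne1$. Under $q$ there are infinitely many isometries with orthogonal ranges.

A diagonal argument now gives isometries $s_j$ in the central sequence algebra such that all $\alpha_g(s_j)$ have pairwise orthogonal ranges. These generate an equivariant copy of the quasi-free action. Reindexing gives a unital equivariant copy of $O_\Gamma$.

Let the free group on $\Gamma\setminus\{1\}$ act on $A$ by the $\alpha_g$, and on $O_\Gamma$ through Γ. Szabó's McDuff theorem [S2, §5] gives unitaries $y_n$ such that the pairs
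$$\big(\mathrm{Ad}(y_n)\circ(\mathrm{id}\otimes1),\; y_n\beta_g(y_n)^*\big)$$
converge to a cocycle conjugacy $A\to A\otimes O_\Gamma$. Here β is the action on the target. Each pair is a morphism of ω-actions of Γ, so the limit is too.

Finally, a Hilbert module isomorphism $A\otimes\ell^2\cong A$ gives an isomorphism of ω-actions $A\otimes\mathbb K\cong A$. ∎

## 3. Crossed products by a normal subgroup

Let $p:G\to\Gamma$ be a continuous surjective homomorphism with amenable kernel $N$. Fix a section $s$ with $s(1)=1$, and let $(B,\beta,v)$ be a $p^*\omega$-action.

The cocycle $p^*\omega$ equals 1 whenever one argument lies in $N$. So the restriction to $N$ is a cocycle action, and we can form the twisted crossed product
$$p_!B=B\rtimes N.$$
Symbols with degree in $N$ are multipliers of $p_!B$. For such a symbol $x$, define symbols $\bar\beta_\gamma(x)$ and $\bar v_{\gamma,\delta}$, again with degrees in $N$, by
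$$\lambda_{s(\gamma)}x=\bar\beta_\gamma(x)\lambda_{s(\gamma)},\qquad \lambda_{s(\gamma)}\lambda_{s(\delta)}=\bar v_{\gamma,\delta}\lambda_{s(\gamma\delta)}.$$

By (2), a triple product is associative if one factor has degree in $N$. Hence $\bar\beta_\gamma$ is multiplicative. It is bijective, extends $\beta_{s(\gamma)}$, and sends the $\lambda_n$ continuously to unitaries. So it defines an automorphism of $p_!B$. Moreover,
$$(x\lambda_{s(\gamma)})(y\lambda_{s(\delta)})=x\,\bar\beta_\gamma(y)\,\bar v_{\gamma,\delta}\,\lambda_{s(\gamma\delta)}.$$
Thus (2) for $G$ says exactly that $(\bar\beta,\bar v)$ is an ω-action of Γ.

This construction has four properties.

**(P1)** It is a functor and preserves ≈. Indeed, a morphism is a multiplicative map of symbols, and we have only regraded the symbols by Γ. For ≈, use the same unitaries and test on compactly supported functions.

**(P2)** For an ω-action $A$ and an ordinary $G$-action $C$, we have $p_!(p^*A\otimes C)=A\otimes p_!C$. This is immediate from the defining formulas.

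**(P3)** If $N$ is discrete, the inclusion $B\to p^*p_!B$ is a morphism. Its unitaries are defined by $\lambda_g=w_g\lambda_{s(p(g))}$.

**(P4)** The map $C^*(N)=p_!\mathbb C\to p_!O_G$ is a $KK^\Gamma$-equivalence. This follows from (F4) and the partial descent functor of Chabert and Echterhoff [CE].

## 4. Proof of Theorem A

**Step 1: a compact extension kills ω.** This is a compact form of a construction of Jones [J].

The coinduced module $H=\mathbb T^\Gamma$ has no higher cohomology, so $\omega=d\kappa$ with $\kappa\in C^2(\Gamma,H)$. Put $N=H/\mathbb T$, a compact metrizable abelian group. Let $G=N\times\Gamma$ be the extension defined by κ modulo $\mathbb T$. It is second countable, locally compact and amenable.

Let $b(n,g)\in H$ be the representative of $n$ whose coordinate at $1$ equals $1$. Then $p^*\kappa\cdot db$ is a continuous $\mathbb T$-valued cochain with coboundary $p^*\omega$.

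**Step 2: a retraction.** Put $Q=p_!O_G\otimes D$.

For each $\chi\in\hat N$, the algebra $O_G$ has a central sequence of isometries $s_n$ on which $N$ acts by χ. The maps $y\mapsto s_n^*ys_n$ converge on $O_G\rtimes N$ to the corresponding dual automorphism. So every ideal is invariant under the dual action, and $O_G\rtimes N$ is simple. Thus $Q$ is a stable Kirchberg algebra with an outer cocycle action of Γ.

The trivial character is an isolated fixed point of $\hat N$. Hence $\mathbb C$, with the trivial action, is an equivariant direct summand of $C^*(N)$. By (P4) and Lemma 1, there are morphisms
$$i:D\to Q,\qquad r:Q\to D,\qquad ri\approx\mathrm{id}_D.$$

**Step 3: an isomorphism over $G$.** By (F3), the class $p^*x\otimes1$ lifts to an isomorphism
$$\Theta:p^*A\otimes O_G\to p^*B\otimes O_G.$$
By (P2), $\Phi=p_!\Theta\otimes\mathrm{id}_D$ is an isomorphism $A\otimes Q\to B\otimes Q$.

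Let $q:G\times_\Gamma G\to\Gamma$ be the projection. The group $G\times_\Gamma G$ acts on $O_G\otimes O_G$ coordinatewise. This action is isometrically shift-absorbing, because $L^2(G)\otimes L^2(G)$ contains the regular representation of the open subgroup $G\times_\Gamma G$.

The two coordinate pullbacks of Θ give isomorphisms
$$\Theta_{12},\Theta_{13}:q^*A\otimes O_G\otimes O_G\to q^*B\otimes O_G\otimes O_G.$$
Subscripts name the tensor factors on which a map acts. By (F1), both have class $q^*x\otimes1\otimes1$, so Lemma 1 gives $\Theta_{12}\approx\Theta_{13}$.

Apply $q_!$, using the section $(s,s)$. Since $\ker q=N\times N$, property (P1) gives
$$\Phi_{12}\approx\Phi_{13}:A\otimes Q\otimes Q\to B\otimes Q\otimes Q.\tag{3}$$

**Step 4: descent.** Define morphisms between $A\otimes D$ and $B\otimes D$ by
$$\varphi=(\mathrm{id}\otimes r)\,\Phi\,(\mathrm{id}\otimes i),\qquad \psi=(\mathrm{id}\otimes r)\,\Phi^{-1}(\mathrm{id}\otimes i).$$
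Morphisms acting on disjoint tensor factors commute. So (3) gives
$$\psi_{13}\varphi_{12}=r_2r_3\,\Phi_{13}^{-1}\Phi_{12}\,i_2i_3\approx r_2r_3i_2i_3\approx\mathrm{id}.$$
Likewise $\varphi_{12}\psi_{13}\approx\mathrm{id}$. By (F2), $\varphi_{12}$ is ≈-equivalent to an isomorphism $A\otimes D\otimes D\to B\otimes D\otimes D$. Lemma 2 now gives $A\cong B$.

**Step 5: K-theory.** Let $x_0\in KK(A,B)$ underlie $x$. The group $N$ acts trivially on $A$ and $B$, and the $KK^N$-class of Θ is $x_0\otimes1$. By Kasparov descent, $[\Phi]=x_0\otimes1_Q$. Hence $[\varphi]=x_0\otimes1_D$, and our isomorphism induces $x_*$.

The statement on kernels follows, since conjugate kernels have isomorphic lifts. For unital $A$, use that $\mathrm{Out}(A)$ is the stabilizer of $[1]$ in $\mathrm{Out}(A\otimes\mathbb K)$; we recall the proof in §6. ∎

## 5. A discrete Baez–Stevenson construction

We first construct the substitute for $EH$. Acyclic groups with prescribed centre, and the argument for acyclicity below, go back to Berrick [B].

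**Lemma 3.** *There exist*

- *a countable torsion-free amenable group $L$,*
- *a countable $\mathbb ZL$-module $W$ without additive torsion, and*
- *an $L$-fixed vector $e\in W$ and an additive map $\epsilon:W\to\mathbb Z$ with $\epsilon(e)=1$,*

*such that $E(H)=(H\otimes W)\rtimes L$ is acyclic for every abelian group $H$.*

*Proof.* For a group $S$, let $\mathrm{St}(S)$ be the group of maps $\mathbb Z\to S$ that are trivial near $-\infty$ and constant near $+\infty$. Start with $L_0=1$, $W_0=\mathbb Z$ and $e=1$. Put
$$L_{n+1}=\mathrm{St}(L_n)\rtimes\mathbb Z,\qquad W_{n+1}=\mathrm{St}(W_n)/K_n.$$
Here $\mathbb Z$ acts by shifting, and $K_n$ consists of the finitely supported $\mathbb Ze$-valued maps with sum zero.

Embed $L_n$ and $W_n$ at position 0. The vector $e$ remains fixed. Extend ε by
$$\epsilon(f)=\sum_{k\le m}\epsilon(f(k))-m\,\epsilon(f(+\infty))\qquad(m\text{ large}).$$
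Each $L_n$ is solvable and torsion-free. Each $W_{n+1}$ is torsion-free, since $W_n$ is torsion-free and has $\mathbb Ze$ as a direct summand. Let $L$ and $W$ be the unions.

Put $E_n=(H\otimes W_n)\rtimes L_n$. Placing an element on $\{0\}$, on $[1,\infty)$, or on $[0,\infty)$ defines homomorphisms $\iota,\psi,\psi':E_n\to E_{n+1}$. The images of ι and ψ commute, $\psi'=\iota\cdot\psi$, and the shift conjugates ψ to ψ′.

Take homology with coefficients in a field. Suppose $H_j(E(H))=0$ for $0<j<d$, and let $z\in H_d(E_n)$. After increasing $n$, the coproduct of $z$ is $z\otimes1+1\otimes z$. Then
$$\psi_*z=\psi'_*z=\iota_*z+\psi_*z,$$
so $\iota_*z=0$. By induction, $E(H)$ is acyclic over every field, hence over $\mathbb Z$. ∎

Now let Π be a countable group, let $H$ be a countable Π-module, and let $\Lambda\subset H$ be a submodule. Suppose given an extension
$$1\to H/\Lambda\to J\to\Pi\to1$$
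inducing the module structure. Then the natural map $t:H\to J$ is a crossed module.

The group $J$ acts on $E(H)$ through its action on $H$. The subgroup $H=H\otimes e$ is central in $E(H)$, and $t(H)$ acts trivially. So $h\mapsto(h^{-1},t(h))$ embeds $H$ as a normal subgroup of $E(H)\rtimes J$. Following [BS, Lemma 1], put
$$J^\natural=(E(H)\rtimes J)/H.$$
This group is an extension of Π by $E(H)/\Lambda$.

**Lemma 4.** *(a) Let $\kappa\in H^2(\Pi,H/\Lambda)$ be the class of $J$. Its connecting image $\delta\kappa\in H^3(\Pi,\Lambda)$ vanishes on $J^\natural$.*

*(b) If $\Lambda=0$ and $J$ is torsion-free, then $J^\natural$ is torsion-free.*

*Proof.* (a) Projection to $J$ maps the extension $H\to E(H)\rtimes J\to J^\natural$ to the extension $H/\Lambda\to J\to\Pi$. So the pullback of κ lifts to $H^2(J^\natural,H)$, and δ kills it.

(b) A torsion element lies in the kernel of $J^\natural\to L$, which is $((H\otimes W)\rtimes J)/H$. This kernel maps homomorphically to $J$ by
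$$(y,j)\mapsto t((1\otimes\epsilon)y)\,j.$$
The kernel of that map is isomorphic to $H\otimes\ker\epsilon$. Both it and $J$ are torsion-free. ∎

**Theorem 5.** *For every $\omega\in Z^3(\Gamma,\mathbb Q/\mathbb Z)$ there is an extension $1\to N\to G\xrightarrow{p}\Gamma\to1$ such that*

1. *$G$ is countable, amenable and torsion-free;*
2. *$p^*\omega$ is a coboundary;*
3. *$\tilde K_*(BN)=0$.*

*Proof.* Put $\Lambda=\mathbb Q/\mathbb Z$, and write $\omega=d\kappa$ in the coinduced module $\Lambda^\Gamma$. Let $H$ be the countable submodule generated by Λ and the values of κ. Let $J$ be the extension of Γ defined by κ modulo Λ. By Lemma 4(a), ω becomes a coboundary on $G_1=J^\natural$.

The kernel $N_1=E(H)/\Lambda$ of $G_1\to\Gamma$ fits into a fibration
$$BE(H)\to BN_1\to K(\Lambda,2).$$
The fibre is acyclic, so the second map is a homology isomorphism. Anderson and Hodgkin [AH] proved that $K(\Lambda,2)$ is K-acyclic for finite abelian Λ. Passing to the direct limit in K-homology gives $\tilde K_*(BN_1)=0$.

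To remove torsion, write $G_1=F/R$ with $F$ countable and free. By Higman's theorem [H], the group $J'=F/[R,R]$ is torsion-free. Apply the construction again, with $\Pi=G_1$, module $H'=R/[R,R]$ and zero submodule.

The resulting group $G=(J')^\natural$ is torsion-free by Lemma 4(b). It maps onto $G_1$ with acyclic kernel $E(H')$. Hence $N\to N_1$ is a homology isomorphism, which gives (3). The groups $E(H)$ and $E(H')$ are amenable, so $G$ is amenable. ∎

## 6. The classifying space

Let $X_A$ be the realization of the following bisimplicial set. An $(n,q)$-simplex consists of continuous maps and constants
$$\alpha_{ij}:\Delta^q\to\mathrm{Aut}(A),\qquad u_{ijk}:\Delta^q\to UM(A),\qquad\omega_{ijkl}\in\mathbb T,$$
for $0\le i\le j\le k\le l\le n$. These are trivial when adjacent indices agree, and they satisfy
$$\alpha_{ij}\alpha_{jk}=\mathrm{Ad}(u_{ijk})\alpha_{ik},\qquad \alpha_{ij}(u_{jkl})u_{ijl}=\omega_{ijkl}\,u_{ijk}u_{ikl}.$$
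Let $Y_A$ be the part where $\omega=1$. It is the classifying space of the crossed module $UM(A)\to\mathrm{Aut}(A)$.

Let $C^k$ and $Z^k$ be the simplicial groups of normalized $\mathbb T$-valued cochains and cocycles on $\Delta^\bullet$. Then $C^k$ is contractible and $Z^k=K(\mathbb T,k)$. Rescaling identifies $X_A$ with $Y_A\times_{Z^2}C^2$. So we have a fibre bundle
$$Y_A\to X_A\to K(\mathbb T,3).\tag{4}$$

The group $C^2$ acts freely on $X_A$. Thus $X_A$ is equivalent to $X_A/C^2$, which is the classifying space of the simplicial crossed module $\mathrm{Sing}(UM(A))/\mathbb T\to\mathrm{Sing}\,\mathrm{Aut}(A)$.

An $n$-simplex of $Y_A$ is freely determined by the $\alpha_{0j}$ and the $u_{0jk}$. For stable $A$, the group $UM(A)$ is contractible. So $B\mathrm{Aut}(A)\to Y_A$ is then a weak equivalence, degree by degree.

### Markings

A **marking** of a stable algebra is a class in its $K_0$. From now on stable algebras are marked, and all automorphisms and isomorphisms must preserve markings. The zero marking imposes no condition. Unital algebras and their stabilizations are marked by $[1]$, and tensor products by the product of the markings.

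For a unital Kirchberg algebra $A$, consider in each degree $q$ the stabilization map of crossed modules. It is an isomorphism on kernels, both being $C(\Delta^q,\mathbb T)$.

It is also an isomorphism on cokernels. Given a family θ of marked automorphisms of $A\otimes\mathbb K$, choose a continuous partial isometry $v$ from $1\otimes e_{11}$ to $\theta(1\otimes e_{11})$. Put
$$w=\sum_j\theta(1\otimes e_{j1})\,v\,(1\otimes e_{1j}).$$
Then $\mathrm{Ad}(w^*)\theta$ has the form $\theta_0\otimes\mathrm{id}$. Conversely, a unitary implementing $\theta_0\otimes\mathrm{id}$ commutes with $1\otimes\mathbb K$, so $\theta_0$ is inner.

Hence stabilization changes neither $\mathrm{Out}(A)$ nor the weak homotopy types of $Y_A$ and $X_A$. It suffices to prove Theorem B for marked stable $A$.

### The classifying map

Let $G$ be a countable amenable group. Write $\mathcal A_\omega(G,A)$ for the set of isomorphism classes of outer ω-actions on $A$. Write $\mathcal S_\omega(G,A)$ for the set of vertical homotopy classes of lifts of $\omega:BG\to K(\mathbb T,3)$ through (4).

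An ω-action is a simplicial lift. A simplex $(g_1,\dots,g_n)$ goes to $\alpha_{ij}=\alpha_{g_{ij}}$ and $u_{ijk}=u_{g_{ij},g_{jk}}$, where $g_{ij}=g_{i+1}\cdots g_j$.

The following two operations on simplices preserve ω:
$$(\alpha_{ij},u_{ijk})\mapsto(\varphi_i\alpha_{ij}\varphi_j^{-1},\ \varphi_i(u_{ijk})),$$
$$(\alpha_{ij},u_{ijk})\mapsto(\mathrm{Ad}(w_{ij})\alpha_{ij},\ w_{ij}\alpha_{ij}(w_{jk})u_{ijk}w_{ik}^*).$$
On $BG\times\Delta^1$, take $\varphi_i=\varphi$, or $w_{ij}=w_{g_{ij}}$, when vertex $i$ lies over 1, and take them trivial otherwise. This shows that isomorphic actions give vertically homotopic lifts. We obtain maps
$$c_\omega:\mathcal A_\omega(G,A)\to\mathcal S_\omega(G,A),$$
which commute with pullback, rescaling and tensor products.

The first operation also shows that automorphisms of $A$ act trivially on $\mathcal S_\omega(G,A)$. So both sets depend only on the isomorphism class of $A$.

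**Lemma 6.** *If $G$ is torsion-free and ω is a coboundary, then $c_\omega$ is bijective.*

*Proof.* Rescale to $\omega=1$. Without markings, this is the theorem of Gabe–Szabó [GS] and Meyer [M, Theorem 3.10] that outer actions up to cocycle conjugacy correspond bijectively to $[BG,B\mathrm{Aut}(A)]$.

For surjectivity with markings, realize a given map by an action. Conjugate the action so that the homotopy preserves base points. The homotopy then lifts to the covering space determined by the marking.

For injectivity, an isomorphism of the associated bundles comes from an invertible $KK^G$-class, by [M, Proposition 3.4]. Its underlying KK-class is that of the isomorphism on a fibre, so it preserves markings. Lift it by (F3). ∎

**Lemma 7.** *Tensoring with any element of $\mathcal S_\eta(G,\mathcal O_\infty\otimes\mathbb K)$ is a bijection $\mathcal S_\omega(G,A)\to\mathcal S_{\omega\eta}(G,A)$. Tensoring with the class of $O_G$, or of $O_G\otimes\mathbb K$, is the identity.*

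*Proof.* By (F6), the map $Y_A\to Y_{A\otimes\mathcal O_\infty\otimes\mathbb K}$ is a weak equivalence. Since $Y_{\mathcal O_\infty\otimes\mathbb K}$ is connected, tensoring with any lift is a fibrewise weak equivalence. This proves the first claim.

Tensoring with the trivial action on $\mathcal O_\infty$, or on $\mathcal O_\infty\otimes\mathbb K$, is an idempotent bijection, hence the identity. The class of $O_G$ is trivial because $\mathrm{Aut}(\mathcal O_\infty)$ is weakly contractible. ∎

**Lemma 8.** *If $Z$ is a countable connected CW complex with $\tilde K_*(Z)=0$, then $\mathrm{Map}_*(Z,\mathrm{Aut}(A))$ is weakly contractible.*

*Proof.* Exhaust $Z$ by finite connected subcomplexes $Z_m$ such that each inclusion is zero on reduced K-homology. By the UCT, a composite of two inclusions is zero on reduced K-theory. A composite of four therefore induces the zero KK-class between the algebras $C_0(Z_m\setminus*)$.

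By (F6), every tower $\pi_k\mathrm{Map}_*(Z_m,\mathrm{Aut}(A))$ is pro-trivial. Milnor's exact sequence gives the result. ∎

## 7. Proof of Theorem B

Let Γ be torsion-free. We first prove that $c_\omega$ is bijective for every ω.

### Cocycles with values in the roots of unity

Take $p:G\to\Gamma$ from Theorem 5. By (F5), the augmentation $C^*(N)\to\mathbb C$ is a KK-equivalence. It is Γ-equivariant, so it is a $KK^\Gamma$-equivalence. The algebra $p_!O_G$ is simple [K]. Therefore (P4) and (F3) give
$$p_!O_G\otimes D\cong D,\tag{5}$$
and the unit map $\mathbb C\to p_!O_G$ is a KK-equivalence.

For an outer ω-action $A_1$, put $A_1^\sharp=p^*A_1\otimes O_G$. Lemma 7 gives $c(A_1^\sharp)=p^*c(A_1)$.

**Injectivity.** If $c(A_1)=c(A_2)$, then $A_1^\sharp\cong A_2^\sharp$ by Lemma 6. By (P2), (5) and Lemma 2, we have $p_!(A_j^\sharp)\otimes D\cong A_j$. Hence $A_1\cong A_2$.

**Pullback is injective on $\mathcal S_\omega(\Gamma,A)$.** The map $BG\to B\Gamma$ is a bundle with fibre $BN$. So lifts over $BG$ are sections of a bundle over $B\Gamma$ with fibre $\mathrm{Map}(BN,Y_A)$.

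Pullback is induced by the inclusion of constant maps $Y_A\to\mathrm{Map}(BN,Y_A)$. Since $\Omega Y_A\simeq\mathrm{Aut}(A)$, Lemma 8 shows that this inclusion is a weak equivalence onto a path component. A vertical homotopy that starts in these components stays in them. The claim follows.

**Surjectivity.** Let $f\in\mathcal S_\omega(\Gamma,A)$. By Lemma 6, there is an outer $p^*\omega$-action $B$ with $c(B)=p^*f$.

The restriction of $p^*f$ to $BN$ is constant. By Lemmas 6 and 7 applied to $N$, the restriction $B|_N$ is isomorphic to $A\otimes O_G|_N$, with $N$ acting trivially on $A$. So the inclusion $B\to p_!B$ is isomorphic, as a \*-homomorphism, to
$$A\otimes O_G\to A\otimes p_!O_G.$$
It is therefore a KK-equivalence. Mark $p_!B$ by the image of the marking of $B$.

Put $A_1=p_!B\otimes O_\Gamma$. This is an outer ω-action, and its underlying marked algebra is isomorphic to $A$ by the Kirchberg–Phillips theorem. By (P3) we have a morphism
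$$B\to p^*p_!B\to A_1^\sharp.$$
It is a KK-equivalence, and hence a $KK^G$-equivalence by (F5). So $B\cong A_1^\sharp$ by (F3). Thus $p^*c(A_1)=p^*f$, and $c(A_1)=f$.

### General cocycles

The next lemma combines two known ideas. Twisting a proper algebra by a real cocycle comes from [AKK]. The Pimsner algebra construction follows [M] and [Ki].

**Lemma 9.** *For every $\rho\in Z^3(\Gamma,\mathbb R)$ there is an outer $e^{2\pi i\rho}$-action $D_\rho$ on the marked algebra $\mathcal O_\infty\otimes\mathbb K$.*

*Proof.* Let $(P,\alpha)$ be the proper algebra of (F5), over a proper Γ-space $Z$. Choose a continuous $f\ge0$ on $Z$ whose translates form a locally finite partition of unity. Put
$$m(g,h)=\sum_k\rho(k^{-1},g,h)\,k\cdot f.$$
The cocycle identity gives $dm=\rho$. So the central unitaries $u_{g,h}=e^{2\pi i\,m(g,h)}$ make $(\alpha,u)$ an $e^{2\pi i\rho}$-action on $P$.

Let π be a faithful nondegenerate representation of $P$, of infinite multiplicity, on a separable Hilbert space $\mathcal H$. Consider the correspondence $\mathcal H\otimes P$. Let $\mathcal E$ be the direct sum of its twists by all $k\in\Gamma$. The $k$-th summand consists of symbols $[k,\xi]$ with
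$$\alpha_k(a)[k,\xi]\alpha_k(b)=[k,a\xi b],\qquad\langle[k,\xi],[k,\xi']\rangle=\alpha_k\langle\xi,\xi'\rangle.$$
Define $V_g[k,\xi]=u_{g,k}[gk,\xi]u_{g,k}^*$. This is an automorphism of $\mathcal E$ compatible with $\alpha_g$. The scalar in (1) cancels against its conjugate, so
$$V_gV_h\zeta=u_{g,h}(V_{gh}\zeta)u_{g,h}^*.$$
Hence $(\alpha,u)$ extends to the Toeplitz algebra $\mathcal T_{\mathcal E}$.

As a correspondence, $\mathcal E$ is $\ell^2(\Gamma,\mathcal H)\otimes P$ with left action $\bigoplus_k\pi\alpha_k^{-1}$. By the theorems of Pimsner and Kumjian, as used in [M, Theorem 2.1], $\mathcal T_{\mathcal E}$ is a Kirchberg algebra and $P\to\mathcal T_{\mathcal E}$ is a KK-equivalence. The group Γ acts trivially on $K_0(P)=\mathbb Z$. Take $D_\rho=\mathcal T_{\mathcal E}\otimes D$. ∎

By Lemmas 6 and 7, $\mathcal A_1(\Gamma,\mathcal O_\infty\otimes\mathbb K)$ is a group with unit $D$. It contains $D_\rho\otimes D_{-\rho}$. So there is an outer $e^{-2\pi i\rho}$-action $D'$ with $D_\rho\otimes D'\cong D$. By Lemma 2, tensoring with $D_\rho$ is therefore a bijection
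$$\mathcal A_{\omega_0}(\Gamma,A)\to\mathcal A_{\omega_0e^{2\pi i\rho}}(\Gamma,A)$$
for every $\omega_0$. By Lemma 7, it is also a bijection on the corresponding sets $\mathcal S$.

Choose a $\mathbb Q$-linear complement $V$ to $\mathbb Q$ in $\mathbb R$. Then $\mathbb T\cong\mathbb Q/\mathbb Z\oplus V$. So every ω equals $\omega_0e^{2\pi i\rho}$, where $\omega_0$ takes values in the roots of unity and ρ is a real cocycle. Since $c_{\omega_0}$ is bijective, so is $c_\omega$.

### From ω-actions to kernels

The centre of $M(A)$ is $\mathbb C$. So the conjugacy classes of kernels with obstruction $[\omega]$ are the orbits in $\mathcal A_\omega(\Gamma,A)$ under rescaling by 2-cocycles.

By (4), the classes in $[B\Gamma,X_A]$ lying over $[\omega]$ are the orbits in $\mathcal S_\omega(\Gamma,A)$ of
$$\pi_1\big(\mathrm{Map}(B\Gamma,K(\mathbb T,3)),\omega\big)=H^2(\Gamma,\mathbb T).$$
This action is also by rescaling. Indeed, the loop belonging to a 2-cocycle ν is $\omega\,d\tilde\nu$, where $\tilde\nu$ is a cochain on $B\Gamma\times\Delta^1$ with end values $1$ and ν. Rescaling by $\tilde\nu$ lifts this loop.

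The bijections $c_\omega$ therefore descend to orbits. Together they define the bijection $c$. ∎

## 8. Proof of Corollary C

The space $X_A$ is connected. By Lemma 7 and its proof, tensor product makes it an H-space. So Theorem B shows that the commutative semigroup $\mathcal F_A(\Gamma)$ is a group.

The group $U(A)$ is connected. Its odd homotopy groups are $R=K_0(A)$, and its even homotopy groups vanish. Let $\tilde U$ be its universal cover. The preimage of $\mathbb T$ in $\tilde U$ is $K_0^\#(A)$ [I, §3.2].

Repeat the construction of §6 with $(\tilde U,K_0^\#(A))$ in place of $(U(A),\mathbb T)$. This gives a bundle
$$\tilde Y\to\tilde X\to K(K_0^\#(A),3).\tag{6}$$
The spaces $\tilde X$ and $X_A$ have the same quotient by their contractible groups of 2-cochains, so $\tilde X\simeq X_A$. Izumi defines $\widetilde{\mathrm{ob}}$ by lifting the $u_{g,h}$ to $\tilde U$ and taking the defect in (1). Hence the projection in (6) induces $\widetilde{\mathrm{ob}}$.

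The loop space of $\tilde Y$ is the homotopy quotient of $\mathrm{Aut}(A)$ by $\tilde U$. This is the description in [BS, Lemma 1], combined with the comparison of nerves [BC] in each degree $q$. Since $\mathrm{Aut}(A)$ is weakly contractible, $\pi_k\tilde Y=\pi_{k-2}\tilde U$. This group is $R$ for odd $k\ge5$ and zero otherwise. The same description of $Y_A$ shows that $\tilde Y$ is its 3-connected cover, and hence that of $B\mathrm{Aut}(A\otimes\mathbb K)$.

For $A=\mathcal O_2$, the space $\tilde Y$ is contractible and we are done. Otherwise $K_0^\#(A)\cong\mathbb R\oplus R/\mathbb Z$.

For the algebra $\mathbb C$, the fibre in (6) is contractible and the base is $K(\mathbb R,3)$. So the unit map $\mathbb C\to A$ gives a section of (6) over $K(\mathbb R,3)$. The space $K(R/\mathbb Z,3)$ is acyclic with coefficients in $R$, so all obstructions to extending this section vanish.

Multiplication now gives a weak equivalence
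$$K(K_0^\#(A),3)\times\tilde Y\simeq X_A.$$
Theorem B yields both the surjectivity of $\widetilde{\mathrm{ob}}$ and the description of its kernel. ∎
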